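\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Cl}{Cl}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\SO}{\mathbf{SO}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title[Square factors of discriminants]{Square factors of discriminants of symmetric matrices, and $2$-torsion in class groups}
\author{Claude}
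\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A,B$ be random symmetric integer matrices of size $n\geq 3$, where $A$ may also be kept fixed, and let $\Delta$ be the discriminant of $\det(xA-yB)$. We prove that the square part of $\Delta$ has a limit law, given by a product of local densities. This establishes the tail estimates conjectured by Ho--Shankar--Varma and by Siad. Hence, in every odd degree, the $2$-torsion of the class groups of the fields defined by binary forms has mean size exactly $1+2^{1-r_1-r_2}$, the Cohen--Lenstra--Martinet--Malle value. It also proves the conjecture of Wang and Yu that a positive proportion of symmetric integer matrices have square-free discriminant. This proportion is close to 17\% when $n$ is large.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Random pencils}

Fix $n\geq 3$. A \emph{pencil} is a pair $v=(A,B)$ of symmetric $n\times n$ matrices. It has a binary form and a discriminant,
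$$f_v(x,y)=\det(xA-yB),\qquad \Delta_v=\disc (f_v).$$
We want to know how large the square factors of $\Delta_v$ usually are when $A$ and $B$ have integer entries. Two families will be considered:
\begin{itemize}
\item[(P)] all pencils, with $d=n(n+1)$ coordinates;
\item[(S)] the pencils $(A_0,B)$, where $A_0$ is a fixed nonsingular symmetric integer matrix. The coordinates are the $d=n(n+1)/2$ entries of $B$ on or above the diagonal.
\end{itemize}
When $A_0=I_n$, the number $\Delta_v$ is the discriminant of the characteristic polynomial of $B$.

Let $\Omega\subset\R^d$ be a bounded set of positive volume whose boundary has measure zero, for instance a ball or a cube. For large $T$, we write $\PP_T$ for the uniform probability on $\Z^d\cap T\Omega$. The Haar probability on $\Z_p^d$ is denoted by $\mu_p$.

\subsection{Discriminants}

Let $m_v$ be the largest integer whose square divides $\Delta_v$, with $m_v=0$ if $\Delta_v=0$. Our main theorem says that $m_v$ stays bounded in probability.

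\begin{thm}\label{main}
In both families, for every $m\geq1$,
$$\lim_{T\to+\infty}\PP_T(m_v=m)=q_m:=\prod_p\mu_p\left(\left\lfloor \tfrac12\ord_p\Delta_v\right\rfloor=\ord_p m\right),$$
and $\sum_{m\geq1}q_m=1$. Moreover, there is a constant $C$, independent of $\Omega$, such that for all $M\geq2$,
\begin{equation}\label{tail}
\lim_{T\to+\infty}\PP_T\left(p^2\mid\Delta_v\text{ for some prime }p>M\right)\leq\frac{C}{M\log M}.
\end{equation}
\end{thm}

For $n=3$, estimates like (\ref{tail}) come from the parametrization of quartic rings \cite{Bquartic,BHS}. For $n\geq4$ they were conjectured, and known to follow from a form of the $abc$ conjecture; see \cite[\S5]{HSV}, \cite[Conjecture 6.3]{Siad} and \cite{Swa}. The corresponding problem where one draws the coefficients of $f$, and not the entries of a pencil, was solved by Bhargava, Shankar and Wang \cite{BSW1,BSW2}. Their theorems do not give (\ref{tail}), because a sparse set of forms could a priori carry a positive proportion of the pencils.

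Let $\rho_n(p)$ be the measure of the set of monic polynomials of degree $n$ over $\Z_p$ whose discriminant is not divisible by $p^2$. The product $\rho_n=\prod_p\rho_n(p)$ is positive, and tends to $0.3070\ldots$ as $n\to\infty$ \cite[\S1]{BSW1}.

\begin{cor}\label{wangyu}
The symmetric integer matrices of size $n$ whose characteristic polynomial has square-free discriminant have density
$$\frac{\rho_n\,\epsilon_n}{\prod_{1\leq i<n/2}\zeta(2i)}>0,$$
where $\epsilon_n=1$ for odd $n$, and $\epsilon_n=\prod_{p>2}\big(1-\left(\frac{-1}{p}\right)^{n/2}p^{-n/2}\big)$ for even $n$. This density tends to $0.1686\ldots$ as $n\to\infty$.
\end{cor}

Positivity was conjectured by Wang and Yu \cite[Remark 1]{WY}. They showed that if $B$ is such a matrix, the only rational orthogonal matrices $Q$ for which ${}^tQBQ$ is integral are the signed permutations. The conjecture has recently come up again in Martin's work on ideal lattices \cite{Martin}.

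\subsection{Class groups}

An irreducible integer binary form $f$ of degree $n$ defines an order $R_f$, of discriminant $\disc(f)$, in a number field $\K$. By work of Wood \cite{Wood}, when $n$ is odd the classes of pencils with form $f$ describe the $2$-torsion of the class group of $R_f$. A \emph{monogenised field} is a pair $(\K,\theta)$ with $\OO_\K=\Z[\theta]$, where $\theta$ is taken modulo $\Z$. Its height is $\max|a_i|^{1/i}$, where $x^n+a_1x^{n-1}+\dots+a_n$ is the minimal polynomial of the representative with $0\leq\Tr\theta<n$. We write $\Cl^+$ for the narrow class group.

\begin{thm}\label{class}
Let $n\geq5$ be odd, and fix a signature $(r_1,r_2)$.
\begin{enumerate}
\item Order the irreducible integer binary forms of degree $n$ and signature $(r_1,r_2)$ with $R_f=\OO_\K$ by the size of their largest coefficient, or order their $\SL(2,\Z)$-classes by Julia invariant. The means of $|\Cl(\K)[2]|$ and $|\Cl^+(\K)[2]|$ exist, and are
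$$1+2^{1-r_1-r_2}\quad\text{and}\quad 1+2^{-r_2}.$$
\item Order the monogenised fields of degree $n$ and signature $(r_1,r_2)$ by height. The same means exist, and are
$$1+2^{2-r_1-r_2}\quad\text{and}\quad 1+2^{-(n-1)/2}+2^{-r_2}.$$
\end{enumerate}
\end{thm}

Ho, Shankar and Varma \cite[Theorem 2]{HSV} for (1), and Siad \cite[Theorem 1.1]{Siad} for (2), proved that these numbers are upper bounds, and that equality follows from a tail estimate. They obtained equality unconditionally only for $n=3$. What we add is the tail estimate. The first value in (1) is the one predicted by the Cohen--Lenstra--Martinet--Malle heuristics. Comparing it with (2), one sees that monogenicity doubles the mean number of classes of order two in every odd degree, as Bhargava, Hanke and Shankar \cite{BHS} found for cubic fields.

\subsection{Concluding remarks}

Our scheme is the one by which Maucourant \cite{Mau} found the law of the square part of $\Tr(\gamma)^2-4$ for $\gamma\in\SL(2,\Z)$. Primes below a small power of $T$ are treated by equidistribution. For larger primes, one observes that the bad values of the invariant are rare by a power of $T$, and multiplies by a bound for the fibres of the invariant, in which a loss of $T^\varepsilon$ is harmless. In \cite{Mau} the fibre bound is a variant of a lemma of Bourgain and Kontorovich \cite{BK}.

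Here the fibre above $f$ is governed by $|\Cl(\K)[2]|$, and we have no good bound for this number. So we keep it as a weight, and show that bad forms are rare even with this weight. The new ingredient is Hecke's theorem that the different is a square in the class group. It shows that the weight also counts unimodular lattices which are modules over the \emph{maximal} order. On such a lattice, a square factor $p^2$ of $\disc(f)$ becomes visible modulo $p$, as an eigenspace of dimension two. In the notation of \cite{Mau}, we trade the conductor $f_\gamma$ for the index $u_\gamma$.

Turning a condition mod $p^2$ into a condition mod $p$ is an idea of Bhargava \cite{Bsieve}, who does it inside a rational orbit. In \cite{BSW1,BSW2} it is done by attaching one explicit orbit to each form. Trace forms on square roots of the inverse different are classical \cite{Bayer}, and they were parametrized and counted by Swaminathan \cite{Swa}.

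Let us state the limits of our results. Theorem \ref{class} concerns the above families, not all fields ordered by discriminant. We give no rate of convergence in Theorem \ref{main}. Finally, $n$ is fixed: the conjecture of Lvov and Van Werde \cite[Conjecture 1.7]{LVW}, where $n$ grows and the entries do not, is a different problem.

\subsection{Plan of the paper}

Sections \ref{arith} and \ref{sieve} collect the algebraic and sieve-theoretic tools. Section \ref{proofmain} derives Theorem \ref{main} from three facts. The first two are proved in section \ref{tame}. The third, which is the weighted estimate for large primes, occupies sections \ref{counting} to \ref{binary}. The local factors of Corollary \ref{wangyu} are computed in section \ref{local}, and Theorem \ref{class} is deduced in section \ref{classgroups}.

Implied constants may depend on $n$, $A_0$, $\Omega$ and on the auxiliary parameters $M,L,\varepsilon,\kappa,\eta$. Those appearing in exponents depend only on $n$.

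\section{Arithmetic quantities associated to a form $f$}\label{arith}

In this section $f$ is an integer binary form of degree $n$, irreducible over $\Q$, and $f_0=f(1,0)$. We put $\K=\Q[x]/(f(x,1))$, we call $\theta$ the class of $x$, and $\mathfrak d$ the different of $\K$. A monic polynomial is identified with the corresponding form.

\subsection{Self-dual ideals}

Let $s(f)$ be the order of the group
$$\{\beta\in\K^\times:\ \beta\OO_\K\text{ is the square of an ideal}\}/\K^{\times2}.$$
It is equal to $2^{r_1+r_2}|\Cl(\K)[2]|$. A \emph{self-dual ideal} is a pair $(I,\alpha)$, where $I$ is a fractional ideal of $\OO_\K$, $\alpha\in\K^\times$, and $\alpha I^2=\mathfrak d^{-1}$. The last condition says that the form
$$b(x,y)=\Tr(\alpha xy)$$
is integral and unimodular on $I$. The pairs $(I,\alpha)$ and $(\gamma I,\gamma^{-2}\alpha)$, for $\gamma\in\K^\times$, are said to be in the same class.

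\begin{lem}\label{hecke}
There are exactly $s(f)$ classes of self-dual ideals.
\end{lem}
\begin{proof}
The ideal $I$ is determined by $\alpha$, and it exists if and only if $\alpha\mathfrak d$ is the square of an ideal. Hecke's theorem \cite[Theorem 176]{Hecke} states that the class of $\mathfrak d$ is a square in $\Cl(\K)$. So the set of such $\alpha$ is not empty. Modulo squares, it is then a coset of the above group.
\end{proof}

\subsection{Weak primes}

Adapting the terminology of \cite{Bsieve,BSW1}, we call a prime $p>n$ \emph{weak} for $f$ if $p\nmid f_0$, if $f(x,1)$ has exactly $n-1$ distinct roots in $\overline{\F}_p$, and if $p^2\mid\disc(f)$. Then $\theta$ is integral at $p$, so it acts on $I/pI$ for every fractional ideal $I$ of $\OO_\K$.

\begin{lem}\label{weak}
If $p$ is weak for $f$, there is $r\in\F_p$ such that the kernel of $r-\theta$ on $I/pI$ has dimension at least $2$.
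\end{lem}
\begin{proof}
By Hensel's lemma, $f(x,1)=f_0\,q(x)g(x)$ in $\Z_p[x]$, where $q=(x-r)^2-e$ with $p\mid e$, and $g$ is monic, separable mod $p$ and prime to $q$ mod $p$. Then $\ord_pe=\ord_p\disc(f)\geq2$. So $(\theta-r)/p$ is integral in the factor $\Q_p[x]/(q)$ of $\K\otimes\Q_p$. Hence $\theta-r$ kills the corresponding summand of $I/pI$, which has dimension $2$.
\end{proof}

\subsection{Two lemmata on ranks}

\begin{lem}\label{eigen}
Let $\Theta$ be a rational matrix with irreducible characteristic polynomial, and let $U\subsetneq\Q^n$ be a subspace. Then $U\otimes\C$ contains no eigenvector of $\Theta$.
\end{lem}
\begin{proof}
The $n$ eigenlines are Galois conjugate and span $\C^n$. If $U\otimes\C$ contained one of them, it would contain them all.
\end{proof}

The integer $R$ below plays a role close to that of the $Q$-invariant in \cite{BSW1}.

\begin{lem}\label{rank}
Let $C,D$ be integer matrices of size $k\times l$, with $l\leq k\leq n$, whose entries are bounded by $H\geq2$. Assume that $rC-D$ has rank $l$ for every $r\in\C$. Then there is an integer $0<R\leq H^{O(1)}$ such that, for every prime $p\nmid R$ and every $r\in\F_p$, the matrix $rC-D$ has rank $l$ over $\F_p$.
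\end{lem}
\begin{proof}
The maximal minors $g_1,g_2,\ldots\in\Z[r]$ have no common complex root. Say $g_1\neq0$. If $g_1$ is constant, take $R=|g_1|$. Otherwise, some combination $g=\sum c_jg_j$ with $c_j\in\{0,\dots,n\}$ vanishes at no root of $g_1$, because a product of at most $n$ nonzero linear forms in the $c_j$ cannot vanish on this grid. The resultant of $g_1$ and $g$ is nonzero and lies in the ideal $(g_1,g)$ of $\Z[r]$. Take for $R$ its absolute value.
\end{proof}

\section{Equidistribution, and the geometric sieve}\label{sieve}

\subsection{Congruence conditions}

As $T\to+\infty$, the reduction of $v$ modulo a fixed integer becomes uniformly distributed. Also, for $q\leq T$, each class mod $q$ has probability $O(q^{-d})$. We will further use the following form of Ekedahl's sieve.

\begin{thm}[{\cite{Eke}, \cite[Theorem 3.3]{Bsieve}}]\label{ekedahl}
Let $\mathcal Z$ be a closed subscheme of $\mathbf A^d_\Z$ whose generic fibre has codimension at least $2$. Then
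$$\lim_{M\to+\infty}\limsup_{T\to+\infty}\PP_T\big(v\bmod p\in\mathcal Z(\F_p)\text{ for some prime }p>M\big)=0.$$
\end{thm}

\subsection{Mild pencils}

A matrix is \emph{cyclic} if it has a cyclic vector. Equivalently, all its eigenspaces over the algebraic closure are lines.

\begin{lem}\label{submersion}
Let $A$ be an invertible symmetric matrix over a field of characteristic $\neq2$. The map from symmetric matrices to monic polynomials which sends $B$ to the characteristic polynomial of $\Theta=A^{-1}B$ has surjective differential wherever $\Theta$ is cyclic.
\end{lem}
\begin{proof}
The matrix $\Theta$ runs over the space $\mathcal S$ of $A$-self-adjoint operators. The trace pairing is nondegenerate on $\mathcal S$, since the skew-adjoint operators form an orthogonal complement. The differential is $\Theta'\mapsto-\Tr(\adj(x-\Theta)\Theta')$. The $n$ coefficients of $\adj(x-\Theta)$ lie in $\mathcal S$ and have the same span as $1,\Theta,\dots,\Theta^{n-1}$. So they are independent when $\Theta$ is cyclic.
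\end{proof}

Call a pencil over a field \emph{mild} if $\Delta_v\neq0$, or if $A$ is invertible and $A^{-1}B$ is cyclic with exactly $n-1$ distinct eigenvalues. In characteristic $0$ or $p>n$, the pencils which are not mild are the points of a closed subscheme $\mathcal Z\subset\mathbf A^d_\Z$. Indeed, they are those with $\Delta_v=0$ for which either $\det A=0$, or the powers $0,\dots,n-1$ of $\adj(A)B$ are dependent, or the Sylvester matrix of $f_v(x,1)$ and its derivative has corank at least $2$.

\begin{lem}\label{codim}
In both families, the generic fibre of $\mathcal Z$ has codimension at least $2$, and $\mu_p(p^2\mid\Delta_v)=O(p^{-2})$.
\end{lem}
\begin{proof}
Fix an invertible complex $A$. If $A^{-1}B$ is not cyclic, then $B=rA-S$ with $S$ symmetric of corank at least $2$. Such $S$ have codimension $3$, so such $B$ have codimension at least $2$. Among the other $B$, those giving at most $n-2$ distinct eigenvalues have codimension at least $2$, by Lemma \ref{submersion}. In family (P) there remains the locus $\det A=\Delta_v=0$. It has codimension $2$, since $\det A$ is irreducible and diagonal pencils show that it does not divide $\Delta_v$.

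Let $p>n$. At a mild point of $\F_p^d$ where $\Delta_v=0$, the gradient of $\Delta_v$ is nonzero. This follows from Lemma \ref{submersion}, since $c\mapsto\disc(g+c)$ has a simple zero at $0$ when $g$ is monic with exactly $n-1$ distinct roots. So a proportion $1/p$ of the lifts of such a point satisfy $p^2\mid\Delta_v$. There are $O(p^{d-1})$ such points, and $O(p^{d-2})$ points in $\mathcal Z(\F_p)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

\subsection{The three facts}

Given $M>n$ and $L\geq1$, we say that $v\in\Z^d\cap T\Omega$ is \emph{tame} if:
\begin{itemize}
\item $f_v$ is irreducible over $\Q$;
\item $v$ mod $p$ is mild for every prime $p>M$;
\item $\ord_p\Delta_v\leq L$ for every prime $p\leq M$;
\item $|\Delta_{v/T}|\geq1/L$, where in family (S), $v/T$ means $(A_0,B/T)$.
\end{itemize}
The content of $f_v$ is then bounded, because it divides $\Delta_v$ and has no prime factor $p>M$. The theorem rests on the next three statements.

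\begin{prop}\label{fact1}
For every $\varepsilon>0$, there exist $M$ and $L$ such that for large $T$, with probability at least $1-\varepsilon$, the pencil $v$ is tame and no prime $M<p\leq T^{1/2}$ satisfies $p^2\mid\Delta_v$.
\end{prop}

\begin{prop}\label{fact2}
For every $\varepsilon>0$, uniformly in the irreducible form $f$, the number of tame pencils with $f_v=f$ is $O(T^\varepsilon s(f))$.
\end{prop}

\begin{prop}\label{fact3}
For every $\kappa>0$, there exists $\delta>0$ such that the following holds for $X\geq2$. The sums are restricted to irreducible $f$ of degree $n$ having a weak prime $p>X^\kappa$.
\begin{itemize}
\item[(a)] Over the monic integer polynomials whose roots have modulus at most $X$, we have $\sum s(f)\ll X^{n(n+1)/2-\delta}$.
\item[(b)] Over the primitive integer forms whose coefficients have modulus at most $X$, we have $\sum s(f)\ll X^{n+1-\delta}$.
\end{itemize}
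\end{prop}

\subsection{Deduction of the theorem}

Let $\varepsilon>0$, and take $M,L$ from Proposition \ref{fact1}. Suppose that $v$ is tame, and that $p^2\mid\Delta_v$ for a prime $p>T^{1/2}>M$. As $v$ is mild mod $p$, the prime $p$ is weak for $f_v$.

In family (P), it is also weak for the primitive part of $f_v$, which determines $f_v$ up to $O(1)$ choices. We apply Proposition \ref{fact3}(b) with $X\asymp T^n$ and $\kappa=1/(3n)$. In family (S), it is weak for the characteristic polynomial of $\adj(A_0)B$, which determines $f_v$ and defines the same field. We apply Proposition \ref{fact3}(a) with $X\asymp T$ and $\kappa=1/3$.

In both cases, the sum of $s(f)$ over the forms $f=f_v$ that occur is $O(T^{d-\delta})$. By Proposition \ref{fact2}, there are $O(T^{d-\delta/2})$ such pencils. Therefore
\begin{equation}\label{tight}
\limsup_{T\to+\infty}\PP_T\left(p^2\mid\Delta_v\text{ for some }p>M\right)\leq\varepsilon .
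\end{equation}
This remains true if $M$ is increased.

Prescribing $\ord_pm_v$ for all $p\leq M$ is a congruence condition, so its probability tends to the product of the local factors for $p\leq M$. Letting $M\to+\infty$ and using (\ref{tight}), we get $\PP_T(m_v=m)\to q_m$. The above also shows that, with probability at least $1-\varepsilon-o(1)$, the integer $m_v$ is positive and bounded in terms of $M$ and $L$. Hence $\sum q_m=1$. In the same way, the limit in (\ref{tail}) exists and equals
$$1-\prod_{p>M}\big(1-\mu_p(p^2\mid\Delta_v)\big).$$
This does not depend on $\Omega$, and Lemma \ref{codim} gives the bound. \qed

\section{Tame pencils}\label{tame}

\subsection{Proof of Proposition \ref{fact1}}

The polynomial $\det(xA-B)$, in $x$ and the coordinates of $v$, is irreducible, since replacing $B$ by $xA-B$ turns it into the generic symmetric determinant. By Hilbert's irreducibility theorem, in its density form \cite[Chapter 13]{Serre}, $f_v$ is irreducible with probability $1-o(1)$. By Lemma \ref{codim} and Theorem \ref{ekedahl}, if $M$ is large, the second condition of tameness fails with probability at most $\varepsilon/4$ for large $T$. By Lemma \ref{codim} again,
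$$\sum_{M<p\leq T^{1/2}}\PP_T(p^2\mid\Delta_v)\leq c\sum_{p>M}p^{-2}$$
with $c$ independent of $M$. This is at most $\varepsilon/4$ for large $M$. We now fix $M$. Since $\Delta_v$ is a nonzero polynomial, its zero sets in $\R^d$ and in $\Z_p^d$ have measure zero. So if $L$ is large, the last two conditions fail with probability at most $\varepsilon/4$ for large $T$. \qed

\subsection{Proof of Proposition \ref{fact2}}

The group $\GL(n,\Z)$ acts on pencils by $(A,B)\mapsto({}^tgAg,{}^tgBg)$. The proposition is the product of the two following bounds.

\begin{lem}
A class of pencils contains $O(1)$ tame pencils.
\end{lem}
\begin{proof}
For tame $v$, the pencil $v/T$ lies in a fixed compact set on which $\Delta\neq0$. Each pencil of this set can be written
$$\big({}^th\,\mathrm{diag}(a_i)\,h,\ {}^th\,\mathrm{diag}(b_i)\,h\big),\qquad h\in\GL(n,\C),\quad |a_i|^2+|b_i|^2=1,$$
with distinct points $(a_i:b_i)$. Locally $h$ can be chosen continuously, so by compactness we may assume that $h$ and $h^{-1}$ are bounded. Let $g$ send a tame $v$ to a tame $v'$, with corresponding matrices $h,h'$. Then $hgh'^{-1}$ sends one diagonal pencil to the other. It permutes the coordinate axes, which are the kernels of the singular members. By the normalization, its nonzero entries have modulus $1$. So $g$ is bounded.
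\end{proof}

\begin{lem}
The tame pencils with $f_v=f$ lie in $O(T^\varepsilon s(f))$ classes.
\end{lem}
\begin{proof}
We use the dictionary between pencils and modules, as in \cite{Wood}. Letting $\theta$ act by $A^{-1}B$ makes $\Q^n$ a line over $\K$. Once it is identified with $\K$, the group $\Z^n$ becomes a lattice $\Lambda\subset\K$, and
$$A(x,y)=\Tr(\beta xy),\qquad B(x,y)=\Tr(\beta\theta xy)$$
for some $\beta\in\K^\times$. The pair $(\Lambda,\beta)$ determines the class of $v$, and we may replace it by $(\gamma\Lambda,\gamma^{-2}\beta)$. Put $\Lambda_p=\Lambda\otimes\Z_p$ and $\OO_p=\OO_\K\otimes\Z_p$.

For each $p$, let $j$ be the least element of $\{0,\dots,n\}$ at which $\ord_pf(1,j)$ is minimal. It depends only on $f$ and $p$. Put
$$c=f(1,j),\qquad A_j=A-jB,\qquad\theta_j=\theta/(1-j\theta).$$
Then $\det A_j=c$, the element $\theta_j$ acts as $A_j^{-1}B$, and $A_j(x,y)=\Tr(\beta(1-j\theta)xy)$.

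\emph{Primes $p>M$.} Here $f\not\equiv0$ mod $p$, so $c$ is a unit and $\theta_j$ preserves $\Lambda_p$. It is cyclic mod $p$: either $p\nmid\Delta_v$ and its eigenvalues are distinct, or $j=0$ and this is part of being mild. By Nakayama's lemma, $\Lambda_p=\gamma_pR_p$, where $R_p=\Z_p[\theta_j]$ and $\gamma_p\in(\K\otimes\Q_p)^\times$. The trace dual of $R_p$ is $\chi'(\theta_j)^{-1}R_p$, where $\chi$ is the characteristic polynomial of $\theta_j$. Since $A_j$ is unimodular on $\Lambda_p$, we get
\begin{equation}\label{goodp}
\beta\gamma_p^2\,(1-j\theta)\chi'(\theta_j)\in R_p^\times.
\end{equation}
Note that $R_p=\OO_p$ if $p\nmid\Delta_v$.

\emph{Primes $p\leq M$.} The content of $f$ is bounded, so $\ord_pc=O(1)$ by Lagrange interpolation. The element $c\theta_j$ preserves $\Lambda_p$, and its discriminant $c^{(n-1)(n-2)}\Delta_v$ has bounded valuation. So $p^e\OO_p\subset\Z_p[c\theta_j]$ for some $e$ depending only on $n,M,L$. Write $\OO_p\Lambda_p=\gamma_p\OO_p$. Then
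\begin{equation}\label{badp}
p^e\gamma_p\OO_p\subset\Lambda_p\subset\gamma_p\OO_p.
\end{equation}
The ideal $\mathfrak b_p=p^{2e}\beta\gamma_p^2(1-j\theta)\mathfrak d\,\OO_p$ is integral, because $A_j$ is integral on $p^e\gamma_p\OO_p$. Its norm is generated by the determinant of $A_j$ on this lattice, which has valuation at most $\ord_pc+2ne$. So the family $(\mathfrak b_p)_{p\leq M}$ takes $O(1)$ values.

\emph{Counting.} Fix this family. Together with (\ref{goodp}), it determines the parity of every valuation of $\beta$. This leaves at most $s(f)$ possibilities for $\beta$ modulo squares, and after rescaling we may fix $\beta$ itself. For $p\leq M$, the ideal $\gamma_p\OO_p$ is now known, and (\ref{badp}) leaves $O(1)$ choices for $\Lambda_p$. For $p>M$, two solutions $\gamma_p$ of (\ref{goodp}) differ by an element of $\OO_p^\times$ whose square is in $R_p^\times$. As $\OO_p^\times/R_p^\times$ is a finite abelian group, the number of choices for $\Lambda_p$ is at most
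$$\left|(\OO_p^\times/R_p^\times)[2]\right|\leq\left|\OO_p^\times/\OO_p^{\times2}\right|\leq2^n,$$
and it is at most $1$ if $p\nmid\Delta_v$. Finally, $\prod_{p\mid\Delta_v}2^n\ll T^\varepsilon$ by the divisor bound.
\end{proof}

\section{Counting self-dual ideals}\label{counting}

We begin the proof of Proposition \ref{fact3}. We may assume that $\kappa\leq2/n$, that $X$ is large, and that $f_0>0$. By a \emph{structure} we mean a form $f$ occurring in the sum, together with a class of self-dual ideals of its field. By Lemma \ref{hecke}, the sum to be bounded is the number of structures.

\subsection{Successive minima}

We recall some reduction theory. A Euclidean lattice has a \emph{reduced basis} $(e_i)$, in which $|e_i|$ is comparable to the $i$-th minimum and $\prod|e_i|$ is comparable to the covolume. Any basis with the last property is almost orthogonal, meaning that $|\sum x_ie_i|\asymp\max|x_i||e_i|$. The \emph{type} of a lattice is the list of its successive minima, each rounded down to a power of $2$.

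Given a structure, we equip $\K\otimes\R$ with the norm
$$|x|^2=\sum_{\sigma:\K\to\C}|\sigma(\alpha)|\,|\sigma(x)|^2.$$
In a suitable orthonormal basis, $b$ is diagonal with entries $\pm1$. So $|b(x,y)|\leq|x||y|$, and $I$ has covolume $1$. Let $\lambda=(\lambda_1\leq\dots\leq\lambda_n)$ be the type of $I$. It depends only on the structure.

\begin{lem}\label{minima}
We have $\lambda_i\lambda_{n+1-i}\asymp1$ for all $i$, and $\lambda_1\geq X^{-O(1)}$.
\end{lem}
\begin{proof}
Let $(e_i)$ be a reduced basis. As $b$ is nondegenerate, the integer $b(e_k,e_l)$ is nonzero for some $k\leq i$ and $l\leq n+1-i$. So $\lambda_i\lambda_{n+1-i}\gg1$. The reverse inequalities follow from $\prod\lambda_i\asymp1$. For nonzero $x\in I$ we have $\alpha x^2\in\mathfrak d^{-1}$, so
$$|x|^2\geq|N(\alpha x^2)|^{1/n}\geq|\disc\K|^{-1/n}\geq X^{-O(1)}.\qedhere$$
\end{proof}

Thus only $(\log X)^{O(1)}$ types occur, and they can be treated one at a time. From now on we write
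$$[t]=\min(1,t).$$

\subsection{Averaging over bases}

Call a basis $(e_i)$ of $I$ \emph{adapted} if $|e_i|\leq c\lambda_i$ for all $i$, where $c$ is a large constant depending on $n$. An adapted basis is almost orthogonal. It gives a Gram matrix $G$ for $b$, and a matrix $\Theta$ for the multiplication by $\theta$. The next lemma is a discrete version of the averaging method of \cite{Bquartic}.

\begin{lem}\label{average}
Let $\EE$ be a set of structures of type $\lambda$. Assume that for each $G$, there are at most $N$ matrices $\Theta$ such that $(G,\Theta)$ comes from an adapted basis of a member of $\EE$. Then
$$|\EE|\ll N\prod_{i<j}[\lambda_i\lambda_j].$$
In particular, $|\EE|\ll N$.
\end{lem}
\begin{proof}
The matrix $\Theta$ determines $f$. An isomorphism between two ideals which commutes with $\theta$ is the multiplication by some $\gamma\in\K^\times$, and it respects the forms if and only if $\alpha=\gamma^2\alpha'$. So $(G,\Theta)$ determines the structure, and the basis up to sign.

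From a reduced basis $(e_j)$ we obtain the adapted bases $e_j+\sum_{i<j}c_{ij}e_i$, with integers $0\leq c_{ij}<\lambda_j/\lambda_i$. By Lemma \ref{minima}, their number is
$$\prod_{i,j}\max(1,\lambda_j/\lambda_i)\asymp\prod_{i,j}\max(1,\lambda_i\lambda_j).$$
On the other hand $G_{ij}\ll\lambda_i\lambda_j$, so there are $O(\prod_{i\leq j}\max(1,\lambda_i\lambda_j))$ matrices $G$. Hence $|\EE|\ll N\prod_{i<j}\max(1,\lambda_i\lambda_j)^{-1}$. This is the claim, since $\max(1,t)=t/[t]$ and $\prod_{i<j}\lambda_i\lambda_j\asymp1$.
\end{proof}

In the next two sections, $\eta>0$ is a constant, small in terms of $n$ and $\kappa$. A type is \emph{balanced} if $\lambda_1>X^{-2\eta}$, and \emph{skew} otherwise. In each case we will save a factor $X^\eta$, so that $\delta=\eta/2$ works.

\section{Large prime factors: monic polynomials}\label{monic}

We prove Proposition \ref{fact3}(a). Put $d=n(n+1)/2$, and let $\EE$ be the set of structures of type $\lambda$. Here $\theta$ preserves $I$, and $|\theta x|\leq X|x|$. In an adapted basis, $\Theta$ is an integer matrix, $B=G\Theta$ is symmetric, and
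\begin{equation}\label{sizes}
B_{ij}\ll X\lambda_i\lambda_j,\qquad\Theta_{ij}\ll X\lambda_j/\lambda_i.
\end{equation}
For $j<n$, the span of $e_1,\dots,e_j$ is not stable under $\theta$, so $\lambda_{j+1}\ll X\lambda_j$.

\subsection{Balanced types}

The entries of $G$ and $B$ are $O(H)$, where $H=X^{1+4\eta}$. We fix $G$ and count the matrices $B$. By Lemma \ref{weak}, there are $p>X^\kappa$ and $r\in\F_p$ such that the kernel $E$ of $rG-B$ mod $p$ has dimension at least $2$. Choose $k$ such that $E$ contains a vector $z$ with $z_k\neq0$. Fix $k$ and all the entries of $B$ except $B_{kk}$. This can be done in $O(H^{d-1})$ ways.

The columns of $G$ and $B$ other than the $k$-th are now known. By Lemma \ref{eigen}, these columns of $rG-B$ are independent for every complex $r$. They are dependent mod $p$ for our $r$, because $E$ meets the hyperplane $x_k=0$ nontrivially. By Lemma \ref{rank}, $p$ divides a known nonzero integer of size $X^{O(1)}$, so $p$ takes $O(1)$ values. Since $G$ is invertible mod $p$, one of the maximal minors of these columns is a nonzero polynomial in $r$ over $\F_p$. So $r$ takes $O(1)$ values.

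Suppose that $B$ and $B'$ share all these data, with kernel vectors $z$ and $z'$ as above. Then, mod $p$,
$$0={}^tz\big((rG-B')-(rG-B)\big)z'=(B_{kk}-B'_{kk})z_kz'_k .$$
So $B_{kk}$ is determined mod $p$. By Lemma \ref{average},
$$|\EE|\ll H^{d-1}(1+HX^{-\kappa})\ll X^{d+4d\eta-\kappa}\ll X^{d-\eta}.$$

\subsection{Skew types}

By (\ref{sizes}), we may apply Lemma \ref{average} with
$$N\asymp\prod_{i\leq j}\max(1,X\lambda_i\lambda_j)\asymp X^d\prod_{i\leq j}[X\lambda_i\lambda_j]^{-1}.$$
The factors with $j=n$ are comparable to $1$. So
$$|\EE|\ll X^d\prod_{1\leq i\leq j<n}\frac{[\lambda_i\lambda_{j+1}]}{[X\lambda_i\lambda_j]},$$
where every factor is $O(1)$. We obtain $|\EE|\ll X^{d-\eta}$, unless
\begin{equation}\label{nosaving}
[X\lambda_1\lambda_j]\leq X^\eta\lambda_1\lambda_{j+1}\qquad\text{for }1\leq j<n.
\end{equation}
Let us show that (\ref{nosaving}) forces $\EE$ to be empty.

Whenever the right side of (\ref{nosaving}) is less than $1$, we get $\lambda_{j+1}/\lambda_j\geq X^{1-\eta}$. This applies to $j=1$, since $\lambda_1\leq X^{-2\eta}$ and $\lambda_2^2\leq\lambda_2\lambda_{n-1}\ll1$. It then applies to all $j\leq n-2$, since $\lambda_1\lambda_{n-1}\asymp\lambda_1/\lambda_2\leq X^{\eta-1}$. Finally $\lambda_n/\lambda_{n-1}\asymp\lambda_2/\lambda_1$. So $\lambda_{j+1}/\lambda_j\gg X^{1-\eta}$ for all $j<n$.

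By (\ref{sizes}), the integers $\Theta_{ij}$ with $i\geq j+2$ are $O(X^{2\eta-1})$, hence zero. The entries $\Theta_{j+1,j}$ are $O(X^\eta)$, and they are nonzero because $f$ is irreducible. They are therefore invertible modulo any prime $p>X^\kappa$. So $r-\Theta$ has rank at least $n-1$ mod $p$ for every $r$, which contradicts Lemma \ref{weak}. \qed

\section{Large prime factors: binary forms}\label{binary}

We prove Proposition \ref{fact3}(b). Now $\theta$ need not preserve $I$, and we count its graph in place of its matrix. A sublattice is called \emph{primitive} if the quotient is torsion-free, and $U^\perp$ denotes the symplectic orthogonal of $U$.

\subsection{Counting Lagrangian lattices}

Give $\C^k=\R^k\oplus\R^k$ its usual norm and its usual symplectic form $\omega$.

\begin{lem}\label{lagr}
Let $\Lambda\subset\C^k$ be a lattice on which $\omega$ takes integer values, let $0<\nu_1\leq\dots\leq\nu_k$, and let $c\geq1$. The number of primitive Lagrangian sublattices $W\subset\Lambda$ whose $i$-th minimum lies between $\nu_i/c$ and $c\nu_i$ for all $i$ is
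$$\ll\prod_{i\leq j}\max(1,\nu_i\nu_j),$$
where the constant depends only on $k$ and $c$.
\end{lem}
\begin{proof}
The unitary group acts transitively on the compact space of Lagrangian subspaces. So, after one of $O(1)$ unitary changes of coordinates, $W$ spans the graph of a symmetric matrix $S$ with $\|S\|<1$. The projection $P$ of $W$ to the first factor has a reduced basis $v_1,\dots,v_k$ with $|v_j|\asymp\nu_j$. The matrix with columns $v_j/\nu_j$ has bounded entries, and its determinant is $\gg1$ in absolute value. Expanding repeatedly along the last column, we find a permutation of the coordinates after which the same holds for all its leading principal minors. We fix the change of coordinates and the permutation.

We claim that $P$ has a basis $u_1,\dots,u_k$, with $u_j\in v_j+\sum_{i<j}\Z v_i$, such that the $a$-th coordinate of $u_j$ is $O(\nu_a)$ for all $a$ and $j$. Assume that $u_1,\dots,u_{j-1}$ have been found. Let $\pi$ be the projection to the first $j-1$ coordinates. By the bound on the minors, $\pi$ is invertible on the span of $v_1,\dots,v_{j-1}$, with bounded inverse. Choose $z\in\sum_{i<j}\Z u_i$ such that
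$$\pi(v_j-z)=\sum_{i<j}t_i\pi(u_i),\qquad 0\leq t_i<1,$$
and put $u_j=v_j-z$. The claim holds for $a<j$. Moreover $|z|\ll|\pi(z)|\ll\nu_j$. So $|u_j|\ll\nu_j$, and the claim holds for $a\geq j$.

Now let $W,W'$ be two such lattices, with $|S_{ab}-S'_{ab}|\leq c'/(\nu_a\nu_b)$ for all $a,b$. If the constant $c'$ is small, the integers
$$\omega\big((u_i,Su_i),(u'_j,S'u'_j)\big)={}^tu_i(S'-S)u'_j$$
have modulus less than $1$, so they vanish. As $W$ and $W'$ are Lagrangian and primitive, $W=W'$. It remains to cover the set $\|S\|<1$ by boxes with sides $c'/(\nu_a\nu_b)$, $a\leq b$.
\end{proof}

We also need a special case of a theorem of Franke, Manin and Tschinkel \cite{FMT}: a flag variety of Picard rank one has $O(Y)$ rational points of anticanonical height at most $Y$. For the variety of isotropic subspaces of dimension $n-1$ in a symplectic space of dimension $2n$, the anticanonical bundle is the $(n+2)$-th power of the Pl\"ucker bundle. This gives:

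\begin{lem}\label{fmt}
The standard symplectic lattice $\Z^{2n}$ has $O(H^{n+2})$ primitive isotropic sublattices of rank $n-1$ and covolume at most $H$.
\end{lem}

\subsection{The graph of $\theta$}

Given a structure, we equip $I\oplus I$ with the product Euclidean norm and with the form
$$\omega\big((x,y),(x',y')\big)=b(x,y')-b(y,x').$$
Since $b$ is diagonal with entries $\pm1$ in an orthonormal basis, the ambient space is isomorphic to $\C^n$ with its usual norm and symplectic form. The sublattice
$$W=\{(x,\theta x):\ x\in I,\ \theta x\in I\}$$
is primitive and Lagrangian, and it determines the action of $\theta$. Its first projection is $\mathfrak aI$, where $\mathfrak a$ is the denominator ideal of $\theta$. As $f$ is primitive, $\mathfrak a$ has norm $f_0$ by Gauss's lemma. By Landau's inequality,
$$\covol(W)=f_0\prod_\sigma\big(1+|\sigma(\theta)|^2\big)^{1/2}\ll X.$$
If $p$ is weak for $f$, then $W/pW$ is the graph of $\theta$ on $I/pI$. So Lemma \ref{weak} gives $r\in\F_p$ such that
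\begin{equation}\label{kernel}
E=\{(x,y)\in W/pW:\ y=rx\}\quad\text{has dimension at least }2.
\end{equation}

Let $\nu=(\nu_1\leq\dots\leq\nu_n)$ be the type of $W$. If $i<n$ and $x_1,\dots,x_i\in\K$ are independent over $\Q$, their span is not stable under $\theta$. Hence
\begin{equation}\label{interlace}
\nu_i\gg\lambda_{i+1}\quad(i<n),\qquad\nu_1\cdots\nu_n\ll X.
\end{equation}
So $(\lambda,\nu)$ takes $(\log X)^{O(1)}$ values. Let $\EE$ be the set of structures with given $(\lambda,\nu)$. We must show that $|\EE|\ll X^{n+1-\eta}$.

\subsection{Balanced types}

Fix $G$. An adapted basis identifies $I\oplus I$ with $\Z^{2n}$, and the automorphism $(x,y)\mapsto(x,Gy)$ turns $\omega$ into the standard form. For a balanced type, the composite of these maps multiplies lengths by $O(X^{6\eta})$. So we have to count certain primitive Lagrangian sublattices $W$ of the standard $\Z^{2n}$, of covolume at most $Y$, where $Y\asymp X^{1+6n\eta}$. The space $E$ of (\ref{kernel}) is now the intersection of $W/pW$ with the Lagrangian subspace
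$$\mathcal L_r=\{(x,rGx)\}\subset\F_p^{2n}.$$

Let $U\subset W$ be primitive of rank $n-1$. The lattice $\Z^{2n}\cap U^\perp$ is isometric to the Euclidean orthogonal of $U$ in $\Z^{2n}$, so it has the same covolume as $U$. Thus the plane lattice $\Pi_U=(\Z^{2n}\cap U^\perp)/U$ has covolume $1$. Given $U$, the lattice $W$ is determined by a primitive vector of $\Pi_U$ of length at most $Y/\covol(U)$. Recall that a plane lattice of covolume $D$ has $O(1+t^2/D)$ primitive vectors of length at most $t$.

Take a reduced basis of $W$, and let $U_k$ be spanned by all its vectors except the $k$-th. Then
$$\prod_{k=1}^n\covol(U_k)\asymp\covol(W)^{n-1}\leq H_0^n,\qquad\text{where }H_0=Y^{1-1/n}.$$
Put $\tau=\kappa/(4n^2)$.

\emph{First case: $\covol(U_k)\leq H_0X^{-\tau}$ for some $k$.} We sum over the dyadic ranges $\covol(U_k)\asymp H$ and use Lemma \ref{fmt}. The number of such $W$ is
$$\ll\sum_{H\leq H_0X^{-\tau}}H^{n+2}(Y/H)^2\ll Y^{n+1}X^{-n\tau}.$$

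\emph{Second case: $\covol(U_k)>H_0X^{-\tau}$ for all $k$.} Then all these covolumes are $O(H_0X^{(n-1)\tau})$. The reductions of the $U_k$ mod $p$ have zero intersection. So we can choose $U=U_k$ whose reduction $\bar U$ does not contain $E$. Let us count the $W$ giving a fixed $U$.

By Lemma \ref{eigen}, the map $(x,z)\mapsto rGx-z$ is injective on $U\otimes\C$ for every complex $r$. For our $p$ and $r$ it is not injective on $\bar U$, since $\bar U$ is a hyperplane of $W/pW$ and $\dim E\geq2$. A reduced basis of $U$ has entries of size $X^{O(1)}$, so Lemma \ref{rank} leaves $O(1)$ values of $p>X^\kappa$. The projection $(x,z)\mapsto x$ is injective on $\bar U$, so some maximal minor is a nonzero polynomial in $r$ over $\F_p$. This leaves $O(1)$ values of $r$.

Fix $p$ and $r$. The image of $\mathcal L_r\cap\bar U^\perp$ in the symplectic plane $\bar U^\perp/\bar U=\Pi_U/p\Pi_U$ is isotropic, so it has dimension at most $1$. It contains the image of $E$. The latter is the whole image of $W$, because $E\not\subset\bar U$. Hence the vector defining $W$ lies in a known sublattice of index $p$ of $\Pi_U$, in which it is still primitive. Summing over dyadic $H\ll H_0X^{(n-1)\tau}$, the number of $W$ in the second case is
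$$\ll\sum_HH^{n+2}\left(1+\frac{Y^2}{H^2X^\kappa}\right)\ll Y^{n+1}\big(Y^{-2/n}+X^{-\kappa}\big)X^{2n^2\tau}\ll Y^{n+1}X^{-\kappa/2}.$$

By Lemma \ref{average}, $|\EE|\ll Y^{n+1}X^{-\kappa/(4n)}$. This is $O(X^{n+1-\eta})$ if $\eta$ is small.

\subsection{Skew types}

Fix $G$, and identify $I$ with $\Z^n$ by an adapted basis. The norms on $\R^n$ coming from the members of $\EE$ are all comparable to $\max\lambda_i|x_i|$, hence to one another. We fix one of them and apply Lemma \ref{lagr}. Then Lemma \ref{average} gives
$$|\EE|\ll Q:=\prod_{i<j}[\lambda_i\lambda_j]\prod_{i\leq j}\max(1,\nu_i\nu_j).$$
By (\ref{interlace}), we have $\prod_{i\leq j}\nu_i\nu_j\ll X^{n+1}$ and $\nu_i\nu_n\gg\lambda_1\lambda_n\gg1$. Therefore
\begin{equation}\label{telescope}
\frac{Q}{X^{n+1}}\ll\prod_{1\leq i\leq j<n}\frac{[\lambda_i\lambda_{j+1}]}{[\nu_i\nu_j]}
=\prod_{j=2}^n\frac{[\lambda_1\lambda_j]}{[\lambda_j^2]}\prod_{1\leq i\leq j<n}\frac{[\lambda_{i+1}\lambda_{j+1}]}{[\nu_i\nu_j]},
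\end{equation}
where the equality is obtained by telescoping in $i$. Every factor on the right is $O(1)$. In particular $Q\ll X^{n+1}$.

If $n$ is odd, then $\lambda_{(n+1)/2}\asymp1$. The factor $j=(n+1)/2$ of the first product gives $|\EE|\ll X^{n+1}\lambda_1\leq X^{n+1-2\eta}$, as required.

Let now $n=2h$, with $h\geq2$. Note that $\lambda_h\ll[\nu_{h-1}]$. We keep the factor $j=h$ of the first product in (\ref{telescope}), and the factor $i=j=h-1$ of the second. This gives
$$\frac{Q}{X^{n+1}}\ll\frac{\lambda_1}{\lambda_h}\cdot\frac{\lambda_h^2}{[\nu_{h-1}]^2}\ll\frac{\lambda_1}{[\nu_{h-1}]}.$$
So we may assume that $[\nu_{h-1}]\leq X^\eta\lambda_1$. Since $X^\eta\lambda_1<1$, this means that
\begin{equation}\label{short}
\nu_{h-1}\leq X^\eta\lambda_1.
\end{equation}

Let $w_1,\dots,w_n$ be a reduced basis of $W$, and let $U$ be spanned by $w_1,\dots,w_{h-1}$. By (\ref{short}), these $h-1$ vectors have coordinates $O(X^\eta)$, so there are $O(X^{n^2\eta})$ choices for $U$. The quotient $W/U$ is a primitive Lagrangian sublattice of $(\Z^{2n}\cap U^\perp)/U$, which is a lattice in a copy of $\C^{h+1}$. By almost orthogonality, the minima of $W/U$ are comparable to $\nu_h,\dots,\nu_n$. If we apply Lemma \ref{lagr} to $W/U$ in place of $W$, the factor $\max(1,\nu_1\nu_n)$ no longer appears. So
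$$|\EE|\ll\frac{X^{n^2\eta}\,Q}{\nu_1\nu_n}\ll\frac{X^{n+1+n^2\eta}}{\lambda_1\nu_n},$$
and we may also assume that
\begin{equation}\label{long}
\nu_n\leq X^{(n^2+1)\eta}/\lambda_1.
\end{equation}

We finish by showing that $\EE$ is empty under (\ref{short}) and (\ref{long}). Let $C,D$ be the integer matrices of the two projections $W\to I$, in reduced bases $(w_j)$ and $(e_i)$. Their $(i,j)$ entries are $O(\nu_j/\lambda_i)$. For $i>h$ we have
$$1/\lambda_i\ll\lambda_h\ll\nu_{h-1}\leq X^\eta\lambda_1.$$
So the entries with $i>h$ and $j<h$ are $O(X^{2\eta}\lambda_1^2)=O(X^{-2\eta})$, hence zero. Thus
$$rC-D=\begin{pmatrix}rC_1-D_1&*\\0&rC_2-D_2\end{pmatrix},$$
with diagonal blocks of sizes $h\times(h-1)$ and $h\times(h+1)$. By (\ref{short}) and (\ref{long}), the entries of $C_1,D_1,C_2,D_2$ are $O(X^{(n^2+2)\eta})$.

For every complex $r$, the first block has rank $h-1$, by Lemma \ref{eigen} applied to the first projection of $U$. The second block has rank $h$. Indeed, a relation between its rows would give an eigenvector of the transpose of $\theta$ vanishing on $e_1,\dots,e_h$, which Lemma \ref{eigen} also forbids. We apply Lemma \ref{rank} to the first block and to the transpose of the second. The two integers $R$ have size $X^{O(\eta)}$, so for small $\eta$ they have no prime factor $p>X^\kappa$. For such a prime, $rC-D$ has rank at least $2h-1=n-1$ for every $r\in\F_p$. This contradicts (\ref{kernel}). The proof of Proposition \ref{fact3}, and with it that of Theorem \ref{main}, is complete. \qed

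\section{Counting symmetric matrices modulo $p$}\label{local}

We prove Corollary \ref{wangyu}. Take $A_0=I_n$. By Theorem \ref{main}, the density in question is $q_1=\prod_p\mu_p(p^2\nmid\Delta_v)$. Let $O_n(\F_p)$ be the group of matrices $Q$ over $\F_p$ with ${}^tQQ=I_n$. Put $N_2=|O_n(\F_2)|$, and $N_p=|O_n(\F_p)|/2$ for odd $p$.

\begin{lem}\label{finitefield}
Let $g\in\F_p[x]$ be monic of degree $n$. Assume that $g$ is separable, or that $p$ is odd and $g$ has exactly $n-1$ distinct roots. Then exactly $N_p$ cyclic symmetric matrices over $\F_p$ have characteristic polynomial $g$.
\end{lem}
\begin{proof}
Let $R=\F_p[x]/(g)$, and let $\ell:R\to\F_p$ be the coefficient of $x^{n-1}$. The nondegenerate symmetric forms on $R$ for which $x$ is self-adjoint are the forms $\phi_\beta(u,w)=\ell(\beta uw)$, with $\beta\in R^\times$. A matrix $B$ as in the statement has $|R^\times|$ cyclic vectors $z$, and each gives an isomorphism $u\mapsto u(B)z$ from $R$ to $\F_p^n$. In this way, the pairs $(B,z)$ correspond bijectively to the pairs formed by some $\beta\in R^\times$ and an orthonormal basis of $\phi_\beta$. So the number of $B$ is $|O_n(\F_p)|$ times the proportion of $\beta$ for which such a basis exists.

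For odd $p$, the condition is that $\det\phi_\beta=N(\beta)\det\phi_1$ be a square. Since $n\geq3$, the polynomial $g$ has a simple irreducible factor. So the norm is onto $\F_p^\times$, and the proportion is $1/2$. For $p=2$, every element of $R$ is a square. So no $\phi_\beta$ is alternating, and each has an orthonormal basis.
\end{proof}

\begin{lem}
We have $\mu_p(p^2\nmid\Delta_v)=\rho_n(p)\,N_p\,p^{-n(n-1)/2}$.
\end{lem}
\begin{proof}
Let $f\in\Z_p[x]$ be monic with $p^2\nmid\disc(f)$. Its reduction $g$ satisfies the hypothesis of Lemma \ref{finitefield}. Indeed, the Sylvester matrix shows that $\deg\gcd(g,g')\leq\ord_p\disc(f)$, and for $p=2$ a discriminant is $0$ or $1$ mod $4$. Any matrix $B$ over $\Z_p$ with characteristic polynomial $f$ is cyclic mod $p$. Otherwise $r-B$ would have corank $2$ mod $p$ for some $r\in\Z_p$, so that $p^2\mid f(r)$ and $p\mid f'(r)$, and then $p^2\mid\disc(f)$.

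For $p=2$ the condition depends only on $g$, and the formula follows from Lemma \ref{finitefield}. For odd $p$, Lemma \ref{submersion} shows that the characteristic polynomials of the symmetric lifts mod $p^2$ of a cyclic symmetric matrix are equidistributed among the monic lifts of $g$. We conclude again by Lemma \ref{finitefield}.
\end{proof}

The orders of the orthogonal groups are classical \cite{MacW}. One has
$$N_p\,p^{-n(n-1)/2}=\prod_{1\leq i<n/2}(1-p^{-2i}),$$
with an additional factor $1-\left(\frac{-1}{p}\right)^{n/2}p^{-n/2}$ when $n$ is even and $p$ is odd. Taking the product over $p$ gives Corollary \ref{wangyu}. The numerical limit follows from $\lim\rho_n\simeq0.307056$ and $\prod_{i\geq1}\zeta(2i)\simeq1.821017$. \qed

\section{Class groups}\label{classgroups}

To obtain Theorem \ref{class}, we have to pass from pencils ordered by size to orbits ordered by height. Let $n$ be odd. Three settings occur:
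\begin{itemize}
\item $\SL(n,\Z)$ acting on all pencils, with the largest coefficient of $f_v$ as height \cite{HSV};
\item $\SL(2,\Z)\times\SL(n,\Z)$ acting on all pencils, with the Julia invariant of $f_v$ as height \cite{HSV};
\item $\SO(A_0,\Z)$, for a unimodular $A_0$, acting on the pencils $(A_0,B)$ with a fixed value $t$ of $\Tr(A_0^{-1}B)$, with the height of monogenised fields \cite{Siad}.
\end{itemize}
In the third setting, the translation $B\mapsto B-(t/n)A_0$ commutes with the group and preserves $\Delta$. We use it to view the integer points as a translate of a lattice in the space of trace zero. In each setting, we replace the height by the power of it which is homogeneous of degree $1$. We call $e$ the dimension of the space, and normalize volumes so that the integer points have density $1$.

Following these papers, call an orbit \emph{irreducible} if its form is irreducible and it does not lie in the distinguished rational orbit, the one attached to the trivial ideal class. We use two results of \cite[\S4]{HSV} and \cite[\S5]{Siad}, where they are stated for each real component.
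\begin{itemize}
\item[(i)] The number of irreducible integer orbits of height less than $T$ is $(c+o(1))T^e$. Here $c<\infty$ is the volume of a fundamental domain in the set of nondegenerate real points of height less than $1$.
\item[(ii)] In the dilate by $T$ of a compact part of this domain, only $o(T^e)$ integer points are not irreducible.
\end{itemize}

\begin{prop}\label{orbits}
In each setting there is a constant $C'$ such that, uniformly in $M\geq2$, the number of irreducible orbits of height less than $T$ with $p^2\mid\Delta_v$ for some prime $p>M$ is at most
$$\frac{C'\,T^e}{M\log M}+o(T^e).$$
\end{prop}
\begin{proof}
Fix $M$ and $\varepsilon>0$. Choose a compact subset $\Omega$ of the fundamental domain, with boundary of measure zero and volume at least $c-\varepsilon$, no two points of which are equivalent. By (ii), $T\Omega$ contains representatives of at least $(c-\varepsilon-o(1))T^e$ irreducible orbits of height less than $T$. By (i), it misses at most $(\varepsilon+o(1))T^e$ of them.

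In the first two settings, (\ref{tail}) for the family (P) shows that at most $(cC/(M\log M)+o(1))T^e$ integer points of $T\Omega$ satisfy the divisibility condition. In the third, we apply (\ref{tail}) to the family (S) and to the cylinder $\Omega'=\{B+sA_0: B\in\Omega,\ 0\leq s\leq1\}$. Its volume is a fixed multiple of that of $\Omega$. Each integer matrix $B$ counted in $T\Omega$ gives at least $T-1$ integer points $B+kA_0$ of $T\Omega'$ with the same discriminant, and distinct $B$ give distinct points. So the same bound holds with another constant. These constants do not depend on $\Omega$, so we can let $\varepsilon\to0$.

This proves the bound for each fixed $M$. It is then uniform in $M$, because the number of orbits in question is nonincreasing in $M$ and $1/(M\log M)\to0$.
\end{proof}

Proposition \ref{orbits} gives the tail estimates assumed in \cite[\S5]{HSV}, and it proves \cite[Conjecture 6.3]{Siad}. Under these estimates, \cite[Theorem 2]{HSV} asserts the equalities of Theorem \ref{class}(1), and \cite[Theorem 1.1]{Siad} asserts those of Theorem \ref{class}(2). \qed

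\end{document}
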